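\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\B}{\mathscr{B}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\begin{document}

\title[A sup-norm exponent independent of the rank]{The sup-norm problem on Siegel modular spaces:\\ a power saving independent of the rank}
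\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is an absolute constant $\delta>0$ such that, for every $n\ge 2$, an $L^2$-normalized Hecke--Maa{\ss} form on a congruence quotient of the Siegel upper half space of rank $n$ with Laplace eigenvalue $\lambda$ is $O((1+\lambda)^{n^2/4-\delta})$ on compact sets. The same saving holds for holomorphic Siegel cusp forms in the weight aspect. The main ingredient is a count of rational symplectic matrices near a maximal compact subgroup, at a precision that does not depend on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

How large an eigenfunction can be at a single point is one of the basic questions about the distribution of its mass. Let $X$ be a locally symmetric space of rank $r$, and let $F$ be an $L^2$-normalized joint eigenfunction of the invariant differential operators, with Laplace eigenvalue $\lambda_F$. Sarnak \cite{Sa} showed by a local argument that
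\begin{equation}\label{generic}
\|F|_\Omega\|_\infty\ll_\Omega(1+\lambda_F)^{(\dim X-r)/4}
\end{equation}
for compact $\Omega\subseteq X$. If $X$ is arithmetic and $F$ is also an eigenfunction of the Hecke operators, one expects to lower the exponent by some $\delta>0$. Iwaniec and Sarnak \cite{IS} did this for arithmetic surfaces, with any $\delta<1/24$.

The first result in higher rank is due to Blomer and Pohl \cite{BP}, who treated $\Sp_4(\Z)$. Blomer and Maga \cite{BM} then treated $\mathrm{PGL}_n(\Z)$, and Marshall \cite{Ma} treated almost all quasi-split groups, among them $\Sp_{2n}$. For non-spherical forms on $\mathrm{GL}_n$ see \cite{BHMM}. In all these results $\delta$ depends on the group, and where it has been computed it tends to zero as the rank grows. Gillman \cite{Gi} obtains $\delta\gg n^{-cn^6}$ from the method of \cite{BM}. For division algebras of prime degree, which have very few subgroups, Toma \cite{To} obtains a polynomial dependence on the degree.

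We show that for the symplectic groups there is no such loss. Let $n\ge2$, let $\mc H$ be the Siegel upper half space of rank $n$, and let $\Gamma\subseteq\Sp_{2n}(\Z)$ be the principal congruence subgroup of some level $M\ge1$. By a \emph{Hecke--Maa{\ss} form} we mean a joint eigenfunction in $L^2(\Gamma\backslash\mc H)$ of the invariant differential operators and of the Hecke operators at the primes not dividing $M$. The exponent in \eqref{generic} is $n^2/4$.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ with the following property. For every $n\ge2$, every compact set $\Omega\subseteq\mc H$ and every $L^2$-normalized Hecke--Maa{\ss} form $F$ on $\Gamma\backslash\mc H$,
\[
\|F|_\Omega\|_\infty\ll_{n,\Gamma,\Omega}(1+\lambda_F)^{n^2/4-\delta}.
\]
\end{theorem}

For holomorphic forms of weight $k$ the analogue of \eqref{generic} is $k^{n(n+1)/4}$. Das and Krishna \cite{DK} improved this for $n=2$.

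\begin{theorem}\label{holo}
With the same $\delta$, every $L^2$-normalized holomorphic Hecke cusp form $F$ of weight $k$ for $\Gamma$ satisfies
\[
\sup_{Z\in\Omega}\,(\det\operatorname{Im}Z)^{k/2}|F(Z)|\ll_{n,\Gamma,\Omega}k^{n(n+1)/4-\delta}.
\]
\end{theorem}

\begin{remarks}
\begin{enumerate}[(1)]
\item For each fixed $n$, the existence of some $\delta=\delta(n)$ in Theorem \ref{main} is due to Marshall. The new assertion is that one $\delta$ serves for all $n$. Our proof does not use his theorem.
\item The form $F$ may be residual or non-tempered, and its spectral parameter may lie on the walls of the Weyl chambers. No bound towards the Ramanujan conjecture is used.
\item The constant $\delta$ is effectively computable but very small. We do not obtain a saving that grows with $n$, and we say nothing about the cusps.
\end{enumerate}
\end{remarks}

We now describe the method. As in \cite{IS,BP}, an amplified pre-trace formula leads to the problem of counting Hecke translates that return close to a given point. Put $G=\Sp_{2n}(\R)$, write $\mc H=G/K$, and let $d(g)$ be the distance from $K$ to $gK$. For a partition $\nu=(\nu_1\ge\dots\ge\nu_n\ge0)$ put
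\[
|\nu|=\sum_i\nu_i,\qquad \varrho(\nu)=\sum_i(n+1-i)\nu_i,\qquad \varrho^-(\nu)=\max(\varrho(\nu)-1,0).
\]
A symplectic matrix has \emph{type $\nu$} at a prime $p$ if its elementary divisors at $p$ are $p^{\pm\nu_1},\dots,p^{\pm\nu_n}$.

\begin{theorem}\label{count}
There is an absolute constant $A\ge20$ with the following property. Let $n\ge2$ and $L\ge 2$, and let $g$ lie in a compact set $\Omega\subseteq G$. There is a set $\mc P$ consisting of all but $O_{n,\Omega}(1)$ of the primes in $(L,2L]$ such that, for distinct $p,q\in\mc P$ and $|\nu|+|\nu'|\le4$, the number of $\gamma\in\Sp_{2n}(\Z[1/pq])$ of type $\nu$ at $p$ and type $\nu'$ at $q$ with
\[
d(g^{-1}\gamma g)\le L^{-A}
\]
is $O_{n,\Omega}\big(p^{\varrho^-(\nu)}q^{\varrho^-(\nu')}\big)$.
\end{theorem}

The point is that $A$ does not depend on $n$. The usual approach, found in various forms in \cite{BL,SV,BM,Ma}, is to show that all the matrices in question lie in one proper algebraic subgroup. This involves a system of equations in about $n^2$ unknowns, so the exponent of the required precision grows with $n$.

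At precision $L^{-A}$ we can only show that the linear span of all short products of our matrices commutes approximately with a complex structure, apart from a small proportion of its dimensions. The exceptional dimensions cannot be ignored, since the entire saving in Theorem \ref{count} is one power of each prime. Two further observations deal with this.
\begin{itemize}
\item If there are too many matrices, then the span contains modulo $p$ a block $V\otimes W$ of matrices with $\dim V,\dim W\ge n-O(1)$.
\item The space $V$ must be \emph{exactly} isotropic, and must remain so when it is enlarged by the action of our matrices. Indeed, a single non-zero symplectic product in $V$ produces the whole block $W\otimes W$. A parity argument shows that a block of this size is incompatible with the complex structure.
\end{itemize}
An isotropic space has dimension at most $n$, so the enlargement stops after $O(1)$ steps. We arrive at an invariant subspace, and the Cartan decomposition then gives the required bound.

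Sections \ref{sec:space}--\ref{sec:amp} deduce Theorems \ref{main} and \ref{holo} from Theorem \ref{count}. Section \ref{sec:dio} reduces Theorem \ref{count} to two $p$-adic propositions, which are proved in Sections \ref{sec:inv} and \ref{sec:noinv}. Implied constants may depend on $n$, $\Gamma$ and $\Omega$, except in Section \ref{sec:noinv}.

\section{The Siegel upper half space and spherical kernels}\label{sec:space}

Put $N=2n$, $J=\left(\begin{smallmatrix}&I_n\\-I_n&\end{smallmatrix}\right)$ and $\langle x,y\rangle=x^\top Jy$. The adjoint of a matrix $X$ for this form is $X^*=J^{-1}X^\top J$. Thus $G$ is defined by $g^*g=1$, and $K=G\cap O(N)$ commutes with $J$. Over any commutative ring we identify $v\otimes w$ with the matrix of $x\mapsto\langle w,x\rangle v$. Then
\begin{equation}\label{tensor}
\begin{gathered}
Y(v\otimes w)Z=Yv\otimes Z^*w,\qquad (v\otimes w)^*=-w\otimes v,\\
(w\otimes v)(v'\otimes w')=\langle v,v'\rangle\,w\otimes w'.
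\end{gathered}
\end{equation}

Let $\mf g=\mf k\oplus\mf p$ be the Cartan decomposition. Let $\mf a\subseteq\mf p$ be the space of matrices $H=\diag(t_1,\dots,t_n,-t_1,\dots,-t_n)$, and let $\mc W$ be the Weyl group. The $n^2$ positive roots are $t_i\pm t_k$ $(i<k)$ and $2t_i$. If $g\in K\exp(H)K$, then $d(g)=\|H\|$.

We need a decay estimate whose exponent grows with $n$. The following simple one suffices.

\begin{lemma}\label{decay}
Let $T\ge1$. Suppose that $f\in C_c^\infty(K\backslash G/K)$ satisfies $\|\Delta^kf\|_2^2\ll T^{n^2+4k}$ for $k=0$ and $k=n^2$. Then $f(g)\ll T^{n^2-n/16}$ whenever $d(g)\ge T^{-1/4}$.
\end{lemma}

\begin{proof}
The dimension of the $K$-orbit of $H\in\mf a$ is the number of positive roots that do not vanish at $H$. If exactly $m\ge1$ of the $t_i$ are non-zero, this number is at least $m(m+1)/2+2m(n-m)\ge 2n-1$. By compactness of the unit sphere of $\mf p$, the orbit of a vector of length $t\ge1/T$ therefore contains $\gg(Tt)^{2n-1}$ points at mutual distance at least $2/T$. The exponential map $\mf p\to\mc H$ does not decrease distances, so the same holds for the $K$-orbit of $gK$, with $t=d(g)$.

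At each of these points $z$, the rescaled interior elliptic estimate with $k=n^2$ gives
\[
|f(g)|^2=|f(z)|^2\ll T^{n(n+1)}\int_{B(z,1/T)}\big(|f|^2+T^{-4k}|\Delta^kf|^2\big).
\]
Summing over $z$ we get $|f(g)|^2\ll T^{2n^2+n}(Td(g))^{1-2n}$. For $d(g)\ge T^{-1/4}$ this gives $f(g)\ll T^{n^2-(2n-3)/8}$, and $(2n-3)/8\ge n/16$.
\end{proof}

\section{Hecke operators}\label{sec:hecke}

Let $p\nmid M$. The matrices $\gamma\in\Sp_{2n}(\Z[1/p])$ of type $\nu$ at $p$ with $\gamma\equiv1\pmod M$ form $\asymp p^{2\varrho(\nu)}$ cosets $\Gamma\gamma_i$. We use the self-adjoint operators
\[
\tau_\nu(p)F(g)=p^{-\varrho(\nu)}\sum_iF(\gamma_ig).
\]
By Macdonald's formula \cite{Mac}, their Satake transforms are related to the Weyl orbit sums by a unitriangular matrix whose entries are polynomials in $1/p$. Hence
\begin{equation}\label{square}
\tau_\nu(p)^2=\sum_{|\kappa|\le2|\nu|}c_{\nu,\kappa}(p)\tau_\kappa(p),\qquad c_{\nu,\kappa}(p)\ll_\nu1.
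\end{equation}
The coefficient $c_{\nu,0}(p)$ of the identity is $p^{-2\varrho(\nu)}$ times the number of cosets, so it is $\gg1$. Taking $\nu=(1)$, we see that the eigenvalues $\lambda_\nu(p,F)$ of any Hecke eigenform satisfy
\begin{equation}\label{large}
|\lambda_{(1)}(p,F)|+|\lambda_{(2)}(p,F)|+|\lambda_{(1,1)}(p,F)|\gg1.
\end{equation}

\section{Pre-trace formula and amplification}\label{sec:amp}

\subsection{The test function}
Let $F$ be as in Theorem \ref{main}, with spectral parameter $\mu\in\mf a_\C^*$. The imaginary part of $\mu$ is bounded, and $T:=1+\|\mu\|\asymp(1+\lambda_F)^{1/2}$. By \eqref{generic} we may assume that $T$ is large.

Fix a smooth $\mc W$-invariant function $\chi\ge0$ on $\mf a$, supported in the unit ball, with $\chi(0)>0$. Put
\[
u(H)=\sum_{w\in\mc W}e^{iw\mu(H)},\qquad \widetilde h(\lambda)=\int_{\mf a}\chi(H)\overline{u(H)}e^{i\lambda(H)}\,dH.
\]
By the Paley--Wiener theorem \cite[Chapter IV]{He}, $\widetilde h$ is the spherical transform of a function $h\in C_c^\infty(K\backslash G/K)$ supported where $d(g)\le1$. We claim that
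\[
\widetilde h(\mu)=\frac1{|\mc W|}\int_{\mf a}\chi|u|^2\gg1.
\]
If not, the integral tends to zero along a sequence of parameters $\mu$. After passing to a subsequence, $\operatorname{Im}\mu$ converges, and each difference $w\mu-w'\mu$ either converges or tends to infinity. This divides $\mc W$ into clusters, and the cross terms between different clusters tend to zero. Each cluster contributes a positive amount in the limit, since its limiting exponential sum does not vanish at $H=0$. This is a contradiction.

Let $f(y)=\int_Gh(yx)\overline{h(x)}\,dx$. This function is supported where $d(y)\le2$, and its spherical transform on $\mf a^*$ is $|\widetilde h|^2$. On $\mf a^*$ the function $\widetilde h$ decays rapidly away from $\mc W\operatorname{Re}\mu$, uniformly in $\mu$, and the Plancherel density is $O((1+\|\lambda\|)^{n^2})$. So $\|h\|_2^2\ll T^{n^2}$, and $f$ satisfies the hypothesis of Lemma \ref{decay}. Therefore
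\begin{equation}\label{fbound}
\|f\|_\infty\ll T^{n^2},\qquad f(y)\ll T^{n^2-n/16}\quad\text{if }d(y)\ge T^{-1/4}.
\end{equation}

\subsection{The amplifier}
Let $g\in G$ lie above $\Omega$ and put $L=T^{1/(4A)}$, so that $L^{-A}=T^{-1/4}$. Let $\mc P$ be given by Theorem \ref{count}. By \eqref{large} there are $\nu\in\{(1),(2),(1,1)\}$ and a set $\mc P'\subseteq\mc P$ of $\gg L/\log L$ primes with $|\lambda_\nu(p,F)|\gg1$. The operator
\[
\mc A=\sum_{p\in\mc P'}\operatorname{sgn}(\lambda_\nu(p,F))\,\tau_\nu(p)
\]
acts on $F$ by a scalar $\gg L/\log L$. By \eqref{square},
\[
\mc A^2=\sum_{p\ne q}\pm\tau_\nu(p)\tau_\nu(q)+\sum_p\sum_{|\kappa|\le4}O(1)\,\tau_\kappa(p).
\]
Let $a(\gamma)$ be the coefficient of the coset $\Gamma\gamma$ in $\mc A^2$. Counting cosets, and applying Theorem \ref{count}, we find
\begin{equation}\label{abound}
\sum_{\Gamma\gamma}|a(\gamma)|\ll L^{4n+2}\le L^{5n},\qquad
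\sum_{d(g^{-1}\gamma g)\le T^{-1/4}}|a(\gamma)|\ll\sum_{p\ne q}\frac1{pq}+\sum_p1\ll L.
\end{equation}

Put $h_g(x)=\sum_{\gamma\in\Gamma}h(g^{-1}\gamma x)$. Then $\widetilde h(\mu)\,\mc AF(g)=\int_{\Gamma\backslash G}F\cdot\mc Ah_g$. The Cauchy--Schwarz inequality and unfolding give the pre-trace inequality
\begin{equation}\label{pretrace}
\frac{L^2}{(\log L)^2}|F(g)|^2\ll\|\mc Ah_g\|_2^2=\sum_{\gamma}a(\gamma)f(g^{-1}\gamma g).
\end{equation}

\subsection{Proofs of Theorems \ref{main} and \ref{holo}}

\begin{proof}[Proof of Theorem \ref{main}]
Each coset $\Gamma\gamma$ contains $O(1)$ elements with $d(g^{-1}\gamma g)\le2$. By \eqref{fbound} and \eqref{abound}, the right hand side of \eqref{pretrace} is
\[
\ll T^{n^2}\big(L+L^{5n}T^{-n/16}\big)\ll T^{n^2}L,
\]
because $L\le T^{1/80}$. Hence $|F(g)|^2\ll T^{n^2}L^{-1/2}$. This is the theorem with $\delta=1/(32A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holo}]
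We may assume that $k$ is large. Lift $F$ to $\Gamma\backslash G$ and put $T=k$. Take for $h$ the reproducing kernel of weight $k$ \cite[Section 6]{Kl}. It satisfies $F(g)=\int_GF(gx)h(x)\,dx$, the associated function $f$ equals $h$, and
\[
|f(y)|\asymp k^{n(n+1)/2}\prod_i(\cosh t_i)^{-k}\qquad(y\in K\exp(H)K).
\]
So \eqref{pretrace} holds again. The function $\phi(y)=\prod_i(\cosh t_i)^{-2n-1}$ is integrable and changes by a bounded factor under bounded translations. Hence the sum of $\phi(g^{-1}\gamma g)$ over any coset $\Gamma\gamma_0$ is $O(1)$. For $d(y)\ge k^{-1/4}$ we have $f(y)\ll e^{-c\sqrt k}\phi(y)$ with $c=c(n)>0$. By \eqref{abound}, the right hand side of \eqref{pretrace} is $O(k^{n(n+1)/2}L)$, and we conclude as before.
\end{proof}

\section{Diophantine analysis}\label{sec:dio}

\subsection{Two local statements}
Let $p$ be a prime. Let $\Lambda\subseteq\Mat_N(\Z_p)$ be a $\Z_p$-submodule with $1\in\Lambda=\Lambda^*$. Write $\Lambda_\ell$ for the span of the products of $\ell$ elements of $\Lambda$, and $\overline\Lambda_\ell$ for the span of its image in $\Mat_N(\Fb)$. We consider the following conditions.
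\begin{enumerate}
\item[(A)] $\Lambda_\ell=\Q_p\Lambda_\ell\cap\Mat_N(\Z_p)$ for all $\ell$.
\item[(B)] For all $\ell,j$ and all $X\in\Q_p\Lambda_\ell$ with $\tr(X\Lambda_j)\subseteq\Z_p$, there is $X_1\in\Lambda_\ell$ with $\tr((X-X_1)\Lambda_j)=0$.
\item[(C$_\ell$)] $\dim\overline\Lambda_\ell\le3n^2$, and there is no subspace $W\subseteq\Fb^N$ with $\dim W\ge2n/3$ and $W\otimes W\subseteq\overline\Lambda_\ell$.
\end{enumerate}

Call a subset of $\Sp_{2n}(\Q_p)$ \emph{coherent} if $\tr(\gamma^{-1}\gamma')\in\Z_p$ for any two of its elements. Let $S_\nu(\Lambda)$ be the set of symplectic matrices of type $\nu$ in $\Q_p\Lambda$. Let $\mc N_\nu(\Lambda)$ be the least number of coherent sets needed to cover it. Clearly $\mc N_0(\Lambda)=1$.

\begin{prop}\label{propinv}
Let $p$ be odd and assume {\rm(A)} and {\rm(B)}. Suppose that $\overline\Lambda_1$ leaves invariant an isotropic subspace of $\Fb^N$ of dimension $n-s$, where $s=0$ or $n\ge4s+7$. Then $\mc N_\nu(\Lambda)\ll_np^{\varrho(\nu)-1}$ for $1\le|\nu|\le4$.
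\end{prop}

\begin{prop}\label{propnoinv}
There are absolute integers $C\ge2$ and $\ell_0\ge1$ with the following property. Let $n\ge8C$ and $p>N$, and assume {\rm(A)}, {\rm(B)} and {\rm(C$_{\ell_0}$)}. Suppose that $\overline\Lambda_1$ leaves invariant no isotropic subspace of $\Fb^N$ of dimension greater than $n-C$. Then $\mc N_\nu(\Lambda)\ll_np^{\varrho(\nu)-1}$ for $1\le|\nu|\le4$.
\end{prop}

We take these for granted in the rest of this section, and put
\[
A=\max\big(1100\,\ell_0,\ 5(16C)^2+1\big),\qquad\eta=L^{-A}.
\]
We may assume that $L$ is large in terms of $n$ and $\Omega$, since otherwise Theorem \ref{count} holds with $\mc P=\emptyset$.

\subsection{The span of the returning matrices}
Let $\|\cdot\|$ be the Hilbert--Schmidt norm, and put
\[
\|X\|_g=\|g^{-1}Xg\|+\eta^{-1}\big\|[g^{-1}Xg,J]\big\|.
\]
This norm is submultiplicative and invariant under $*$. Let $\mc X$ be the set of $X\in\Mat_N(\Z)$ with $\|X\|_g\le L^5$. Let $\mc L_\ell$ be the $\Z$-span of the products of $\ell$ elements of $\mc X$.

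\begin{lemma}\label{close}
The space $E=g^{-1}(\R\mc L_{\ell_0})g$ has a subspace $E'$ of codimension at most $N^2/100$ on which $\|[X,J]\|\le\eta^{1/2}\|X\|$.
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the singular values of the map $X\mapsto[X,J]$ on $E$. Choose a basis of $E$ consisting of conjugates of products of $\ell_0$ elements of $\mc X$. These products are integral, so the basis spans a parallelepiped of volume $\gg1$ for the form $\|X\|^2$. For the form $\|X\|^2+\eta^{-2}\|[X,J]\|^2$ its volume is at most $L^{5\ell_0N^2}$. Hence
\[
\prod_i(1+\sigma_i^2/\eta^2)^{1/2}\ll L^{5\ell_0N^2}.
\]
Each $\sigma_i>\eta^{1/2}$ contributes a factor of at least $L^{A/2}$. So there are at most $11\ell_0N^2/A\le N^2/100$ of them.
\end{proof}

\begin{lemma}\label{good}
For all but $O(1)$ primes $p\in(L,2L]$, the module $\Lambda=\Z_p\mc L_1$ satisfies {\rm(A)}, {\rm(B)} and {\rm(C$_{\ell_0}$)}.
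\end{lemma}

\begin{proof}
Consider a subgroup of $\Z^m$, $m=O(1)$, generated by vectors of size $L^{O(1)}$. Choose a maximal independent set of generators and a non-zero maximal minor of it. This minor has $O(1)$ prime factors exceeding $L$. For every $p$ not dividing it, the chosen generators form a basis of the $\Z_p$-span of the subgroup, and this span is a direct summand of $\Z_p^m$.

Apply this first to $\mc L_\ell$. Then apply it to the image of $\mc L_\ell$ under $X\mapsto(\tr XZ_i)_i$, where the $Z_i$ are the generators chosen for $\mc L_j$. We obtain (A) and (B) for $\ell,j\le N^2$. The spaces $\Q_p\Lambda_\ell$ are constant for $\ell\ge N^2$. By (A) for $\ell=N^2$, so are the modules $\Lambda_\ell$. Hence (A) and (B) hold in general.

The space $E'$ of Lemma \ref{close} meets trivially the $2n^2$-dimensional space of matrices that anticommute with $J$. So $\dim E\le2n^2+N^2/100\le3n^2$.

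Now regard $E$ as a subspace of $\R^N\otimes\R^N$. By \eqref{tensor}, conjugation by $J$ becomes $J\otimes J$. Let $E_{12},E_{23},E_{13}\subseteq(\R^N)^{\otimes3}$ be the three copies of $E\otimes\R^N$, and define $E'_{ik}$ likewise. Let $J_i$ denote $J$ acting on the $i$-th factor. A vector $\xi\in E'_{ik}$ satisfies $\|J_iJ_k\xi-\xi\|\le\eta^{1/2}\|\xi\|$. Since
\[
(J_1J_2)(J_2J_3)(J_1J_3)=-1,
\]
the three spaces $E'_{ik}$ have trivial intersection. Therefore
\[
\dim(E_{12}\cap E_{23}\cap E_{13})\le3N^3/100<(2n/3)^3.
\]
The left hand side is the rank of the kernel of the integral map
\[
(\mc L_{\ell_0})_{12}\oplus(\mc L_{\ell_0})_{23}\oplus(\mc L_{\ell_0})_{13}\longrightarrow\Z^{2N^3},\qquad(\xi,\xi',\xi'')\longmapsto(\xi-\xi',\xi'-\xi'').
\]
Apply the first paragraph to the image of this map. For all but $O(1)$ primes, the kernel modulo $p$ has the same dimension. If $W\otimes W\subseteq\overline\Lambda_{\ell_0}$, this kernel contains a copy of $W^{\otimes3}$. So $\dim W<2n/3$.
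\end{proof}

For bounded $n$ we use the classical argument instead.

\begin{lemma}\label{small}
If $n<8C$, then for every $p$ the set $\mc X$ leaves invariant an $n$-dimensional isotropic subspace of $\Fb^N$.
\end{lemma}

\begin{proof}
The equations $Y^*=-Y$ and $[X,Y]=0$ $(X\in\mc X)$ are linear in $Y$, with integer coefficients of size $O(L^5)$. The matrix $gJg^{-1}$ solves them up to $O(\eta L^5)$. Apply Cramer's rule to a maximal independent subsystem. It gives a real solution $Y=gJg^{-1}+O(\eta L^{5N^2})$, and $\eta L^{5N^2}\le1/L$. So $Y$ has no real eigenvalues.

The sum of the generalized eigenspaces of $Y$ for eigenvalues in the upper half plane has dimension $n$ and is $\mc X$-invariant. It is isotropic because $Y^*=-Y$. Transport it along an isomorphism $\C\cong\overline\Q_p$, and reduce its integral vectors modulo the maximal ideal.
\end{proof}

\subsection{Proof of Theorem \ref{count}}
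Let $\mc P$ be the set of primes given by Lemma \ref{good}. For $p\in\mc P$ and $|\nu|\le4$ we have
\[
\mc N_\nu(\Z_p\mc L_1)\ll p^{\varrho^-(\nu)}.
\]
For $n<8C$ this follows from Lemma \ref{small} and Proposition \ref{propinv}. For $n\ge8C$, either Proposition \ref{propnoinv} applies, or Proposition \ref{propinv} applies with $s<C$.

Let $\gamma$ be one of the matrices to be counted. Then $D\gamma$ is integral, where $D=p^{\nu_1}q^{\nu_1'}\le16L^4$. Also $g^{-1}\gamma g\in K+O(\eta)$, so $\|\gamma\|_g\ll1$ and $D\gamma\in\mc X$. Hence our matrices are covered by $O(p^{\varrho^-(\nu)}q^{\varrho^-(\nu')})$ sets that are coherent at both $p$ and $q$. It remains to show that each such set contains $O(1)$ of them.

Let $\gamma,\gamma'$ be two of our matrices in the same set. Then $u=g^{-1}\gamma^{-1}\gamma'g$ has integral trace, and $u=k+O(\eta)$ with $k\in K$. Thus
\[
\tr u=N-\tfrac12\|k-1\|^2+O(\eta).
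\]
If $\|u-1\|\le1/2$, this forces $\tr u=N$, and then $\|u-1\|\ll\eta^{1/2}$. It follows that $\|\gamma-\gamma'\|<1/D$, so $\gamma=\gamma'$. The matrices in one set are therefore bounded and uniformly separated. \qed

\section{Counting with an invariant subspace}\label{sec:inv}

The argument of this section is close to Marshall's \cite{Ma}. In particular, \eqref{roots} below is an explicit instance of his cocharacter inequality.

\begin{proof}[Proof of Proposition \ref{propinv}]
By (A), $\mc O=\Lambda_{N^2}$ is a ring. The kernel $\mf r$ of the trace form on $\mc O$ is a $*$-stable ideal consisting of nilpotent matrices. By (B), the trace form on $\mc S=\mc O/\mf r$ is perfect. Nilpotent elements of $\mc S/p\mc S$ have trace zero, so $\mc S/p\mc S$ is semisimple. Hence $\mc S$ is a product of matrix algebras over the integers of unramified extensions of $\Q_p$.

Let $\mathbf U$ be the group scheme of elements $u$ of $\mc S$ with $u^*u=1$. As $p$ is odd, it is a product of restrictions of scalars of general linear groups and of isometry groups of unimodular forms. Its identity component $\mathbf U^0$ is reductive over $\Z_p$. Moreover $\mathbf U(\Q_p)=\mathbf U(\Z_p)\mathbf U^0(\Q_p)$, because each orthogonal factor contains an integral reflection.

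By the Cartan decomposition \cite[3.3]{Ti}, $\mathbf U(\Q_p)$ is the union of the sets $\mathbf U(\Z_p)\xi(p)\mathbf U(\Z_p)$, where $\xi$ runs over the cocharacters of a maximal split torus. Such a set consists of $O_n(p^{D(\xi)})$ cosets $u\mathbf U(\Z_p)$. Here $D(\xi)$ is the sum of the positive weights of $\xi$ on $\mf u=\{x\in\mc S:x^*=-x\}$.

The elements of $S_\nu(\Lambda)$ whose images lie in one coset $u\mathbf U(\Z_p)$ form a coherent set. So it suffices to show that $O_n(1)$ cocharacters $\xi$ arise from $S_\nu(\Lambda)$, and that each satisfies $D(\xi)\le\varrho(\nu)-1$.

Write $\xi(t)=\sum_it^ie_i$ with orthogonal idempotents $e_i\in\mc S$. Then $e_i^*=e_{-i}$, and $\tr e_i$ is the rank of an idempotent lift of $e_i$ to $\mc O$. Let $\kappa$ be the partition with $\tr e_i$ parts equal to $i$, for each $i\ge1$. If $\xi$ arises from $\gamma$, then $\xi(p)$ is the image of some $Z_1\gamma Z_2$ with $Z_1,Z_2\in\mc O$. This matrix has eigenvalues $p^{\pm\kappa_i}$. For $k\le n$, its $k\times k$ minors have absolute value at most $p^{\nu_1+\dots+\nu_k}$. So $\kappa_1+\dots+\kappa_k\le\nu_1+\dots+\nu_k$. It follows that there are $O_n(1)$ choices for $\xi$, and that
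\[
|\kappa|\le|\nu|,\qquad\varrho(\kappa)\le\varrho(\nu).
\]

Let $V$ be the invariant isotropic subspace. Its orthogonal $V^\perp$ is also invariant, and $\Fb^N/V^\perp$ is dual to $V$. Let $V_1$ and $V_2$ be the semisimplifications of $V$ and $V^\perp/V$. They are modules over $\mc S\otimes\Fb$. If $x\in\mf u\otimes\Fb$ kills both, then it kills the semisimplification of $\Fb^N$, so $x=0$ by perfectness of the trace form. Thus $\mf u\otimes\Fb$ embeds in $\End V_1\oplus\End V_2$.

Let $\alpha_1,\dots,\alpha_{n-s}$ be the weights of $\xi$ on $V_1$. Let $\pm\beta_1,\dots,\pm\beta_s$, with $\beta_i\ge0$, be its weights on $V_2$. The $|\alpha_i|$ and the $\beta_i$ are the parts of $\kappa$. With $b=\sum\beta_i$ we obtain
\[
D(\xi)\le\sum_{i<k}|\alpha_i-\alpha_k|+4sb.
\]

If $b>0$, then $s>0$ and so $n\ge4s+7$. In this case
\[
D(\xi)\le n(|\kappa|-b)+4sb\le n|\nu|-7\le\varrho(\nu)-1.
\]

If $b=0$, extend the list $(\alpha_i)$ by zeros to length $n$. We have $\varrho(\kappa)=|\kappa|+\sum_{i<k}\max(|\alpha_i|,|\alpha_k|)$. The identity $\max(|x|,|y|)-|x-y|=\operatorname{sgn}(xy)\min(|x|,|y|)$ gives
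\begin{equation}\label{roots}
\varrho(\kappa)-\sum_{i<k\le n}|\alpha_i-\alpha_k|=\frac{|\kappa|}2+\frac12\sum_{t\ge1}\big(\#\{i:\alpha_i\ge t\}-\#\{i:\alpha_i\le-t\}\big)^2.
\end{equation}
For $\kappa\ne0$ this is a positive integer, so $D(\xi)\le\varrho(\nu)-1$. For $\kappa=0$ we have $D(\xi)=0$.
\end{proof}

\section{Counting without an invariant subspace}\label{sec:noinv}

It remains to prove Proposition \ref{propnoinv}. The algebra generated by $\Lambda$ may now be all of $\Mat_N(\Z_p)$, so we may only use products of bounded length. In this section $O(1)$ denotes an \emph{absolute} constant, and $\|X\|$ is the largest $p$-adic absolute value of an entry of $X$. We assume (A), (B) and $p>N\ge32$ throughout.

\subsection{Matrices of bounded complexity}
Let $c\ge1$ be an integer. We say that $X\in\Mat_N(\Q_p)$ has \emph{complexity at most $c$} if
\[
\|X\|\le p^c\qquad\text{and}\qquad X\in\Q_p\Lambda_{cm}+p^m\Mat_N(\Z_p)\quad\text{for all }m\ge1.
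\]
If $X$ and $Y$ have complexity at most $c$, then $X^*$, $p^{-1}X$, $X+Y$ and $XY$ have complexity $O_c(1)$. We also put
\[
\Lambda_j^\sharp=\{X\in\Mat_N(\Q_p):\tr(X\Lambda_j)\subseteq\Z_p\}.
\]
These modules are $*$-stable, contain $\Mat_N(\Z_p)$, and decrease with $j$.

\begin{lemma}\label{ring}
Let $\ell=c(c+1)<j$, and let $X\in\Lambda_j^\sharp$ have complexity at most $c$. There is $X_1\in\Lambda_\ell$ such that
\[
\tr(XYZ)\equiv\tr(X_1YZ)\pmod{p\Z_p}
\]
for all $Y$ of complexity at most $c$ and all $Z\in\Lambda_{j-\ell}$. If such a $Y$ lies in $\Lambda_j^\sharp$, then $XY\in\Lambda_{j-\ell}^\sharp$.
\end{lemma}

\begin{proof}
Choose $X_0,Y_0\in\Q_p\Lambda_\ell$ congruent to $X,Y$ modulo $p^{c+1}$. Then $X_0\in\Lambda_j^\sharp$, and (B) gives $X_1\in\Lambda_\ell$ with $\tr((X_0-X_1)\Lambda_j)=0$. Since $Y_0Z\in\Q_p\Lambda_j$, we have
\[
\tr(XYZ)\equiv\tr(X_0Y_0Z)=\tr(X_1Y_0Z)\equiv\tr(X_1YZ).
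\]
The last assertion follows because $ZX_1\in\Lambda_j$.
\end{proof}

We write $X\in\B_j$ as shorthand for the statement that $X$ has complexity $O(1)$ and lies in $\Lambda^\sharp_{j-O(1)}$, with implied constants \emph{independent of $j$}. Similarly, $X\in\gamma\B_j$ means that $X=\gamma Y$ with $Y\in\B_j$. By Lemma \ref{ring}, for large $j$ we may treat $\B_j$ as a $*$-stable ring containing $\Lambda$, as long as we perform $O(1)$ operations. Its elements have integral trace. We use this notation with two large absolute constants $j\le\omega$, which are fixed at the end.

\subsection{The polar part of a symplectic matrix}
Let $\gamma\in S_\nu(\Lambda)$ with $|\nu|\le4$. For integral $Z$, every minor of $\gamma Z$ has absolute value at most $p^{|\nu|}$. Let $a_k(\gamma,\ell)$ be the least integer $a\ge0$ such that the coefficient of $z^k$ in $\det(1-z\gamma Z)$ has absolute value at most $p^a$ for all $Z\in\Lambda_\ell$. It is non-decreasing in $\ell$ and at most $4$. We call $\gamma$ \emph{stable} for $\Lambda$ if
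\[
a_k(\gamma,1)=a_k(\gamma,\omega)\qquad(1\le k\le4).
\]

The next lemma describes the denominators of a stable matrix by idempotents of small rank. Their construction is in the spirit of Serre's Riesz theory \cite{Se}.

\begin{lemma}\label{polar}
Let $\gamma$ be stable. There are $w\in\gamma\Lambda$ and idempotents $e_1,\dots,e_4$ commuting with $w$ such that $\sum_ss\rk e_s\le|\nu|$ and
\[
e_s\in\B_\omega,\qquad p^se_s\gamma\in\B_\omega,\qquad\Big(1-\sum_se_s\Big)\gamma\in\B_\omega,\qquad e_s\gamma\in we_s\B_\omega.
\]
\end{lemma}

\begin{proof}
Put $a_k=a_k(\gamma,1)$. We use twice that a polynomial of degree less than $p$ with integral values on $\Z_p^m$ has integral coefficients.

For $k\le4$ with $a_k>0$, multiply the coefficient of $z^k$ in $\det(1-z\gamma Z)$ by $p^{a_k}$. The result is an integral polynomial in $Z\in\Lambda$ that is non-zero modulo $p$. The product of these polynomials has degree at most $10<p$, so it takes a unit value at some $Z\in\Lambda$. Fix this $Z$ and put $w=\gamma Z$.

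The eigenvalues of $w$ of absolute value greater than $1$ have a product of absolute value at most $p^{|\nu|}$. If exactly $m\ge1$ eigenvalues have absolute value $p^\sigma>1$, then $m\sigma\in\{1,2,3,4\}$. So for $1\le s\le5$, every eigenvalue $\theta$ is either \emph{large}, meaning $|\theta|\ge p^s$, or \emph{small}, meaning $|\theta|\le p^{s-1/5}$. Let $E_s$ be the spectral projector of $w$ for the large eigenvalues. Let $w_s$ be the inverse of $w$ on the image of $E_s$, extended by zero on its kernel. We have $E_5=0$.

\emph{Traces.} Let $Z'\in\Lambda_\omega$, and put
\[
\Phi(z)=\det(1-zw),\qquad\Psi(z)=\frac{\partial}{\partial t}\Big|_{t=0}\det\big(1-z\gamma(Z+tZ')\big).
\]
The coefficients of $\Psi$ have absolute value at most $p^4$. By stability, the $k$-th one has absolute value at most $p^{a_k}$ for $1\le k\le4$. Consider the Gauss norm for the radius $p^{-s+1/6}$. The terms with $k\ge5$ have norm less than $1$. By the choice of $Z$, the norm of $\Psi$ is therefore at most that of $\Phi$.

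Since $\Phi$ has no zero on this circle, $\Psi/\Phi=-z\tr((1-zw)^{-1}\gamma Z')$ is a Laurent series of norm at most $1$ there. On the same circle,
\[
z(1-zw)^{-1}=\sum_{i\ge0}z^{i+1}w^i(1-E_s)-\sum_{i\ge1}z^{1-i}w_s^i.
\]
The coefficients of $z^1$ and $z^0$ show that $|\tr((1-E_s)\gamma Z')|\le p^{s-1/6}$ and $|\tr(w_s\gamma Z')|\le1$. These traces lie in $\Q_p$, so
\begin{equation}\label{sharp}
p^{s-1}(1-E_s)\gamma\in\Lambda_\omega^\sharp,\qquad w_s\gamma\in\Lambda_\omega^\sharp.
\end{equation}

\emph{Complexity.} We show that $w_s$ has complexity $O(1)$. Let $P(t)=\prod(t-\theta)$, the product being over the large eigenvalues. Its degree $r$ is at most $4$, and we may assume $r\ge1$. We have
\[
(1-zw)^{-1}\prod_{\theta\text{ large}}(1-\theta z)=\adj(1-zw)\prod_{\theta\text{ small}}(1-\theta z)^{-1}.
\]
The coefficients of $\adj(1-zw)$ have norm at most $p^4$. Comparing coefficients of $z^{i+r}$ gives
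\[
\|w^iP(w)\|\le p^{O(1)+i(s-1/5)}\qquad(i\ge0).
\]
Let $h_i$ be the polynomial of degree less than $r$ with $t^{i+1}h_i\equiv1\pmod P$. The element $p^s/t$ of $\Q_p[t]/(P)$ satisfies a monic equation of degree $r$ over $\Z_p$. Its first $r$ powers are represented by polynomials with coefficients of absolute value at most $p^{O(1)}$. So the coefficients of $h_i$ have absolute value at most $p^{O(1)-is}$. Now $th_{i+1}-h_i$ equals $P$ times the coefficient of $t^{r-1}$ in $h_{i+1}$. Therefore
\[
\|w^{i+1}h_{i+1}(w)-w^ih_i(w)\|\le p^{O(1)-i/5}.
\]
The matrix $w^ih_i(w)$ agrees with $w_s$ on the image of $E_s$, and it tends to zero on the kernel. Hence $\|w_s-w^ih_i(w)\|\le p^{O(1)-i/5}$. As $w^ih_i(w)\in\Q_p\Lambda_{2i+6}$, both $w_s$ and $E_s=w_sw$ have complexity $O(1)$.

So the two matrices in \eqref{sharp} lie in $\B_\omega$, and so does $E_s=(w_s\gamma)Z$. Put $e_s=E_s-E_{s+1}$. The bound for the product of the eigenvalues gives $\sum s\rk e_s\le|\nu|$. The remaining assertions follow from
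\[
\sum_se_s=E_1,\qquad p^se_s\gamma=e_s\cdot p^s(1-E_{s+1})\gamma,\qquad e_s\gamma=we_s\cdot w_s\gamma.\qedhere
\]
\end{proof}

\subsection{Idempotents of small rank}
The next lemma is the only place where (C$_\ell$) and the absence of invariant subspaces are used.

\begin{lemma}\label{rank}
Given positive integers $c,j,C$, there is $\ell=\ell(c,j,C)$ with the following property. Let $n\ge8C$ and assume {\rm(C$_\ell$)}. Suppose that $\overline\Lambda_1$ has no invariant isotropic subspace of dimension greater than $n-C$. Let $f\in\Lambda_\ell^\sharp$ be an idempotent of rank $r\le4$ and complexity at most $c$. Then the bilinear form
\[
(Y,Z)\longmapsto\tr(YfZ)\bmod p
\]
on $\Lambda_j\times\Lambda_j$ has rank at most $(n-C)r$.
\end{lemma}

\begin{proof}
We extend scalars to the ring of integers $R$ of the maximal unramified extension of $\Q_p$. This preserves (A), (B) and Lemma \ref{ring}. We use induction on $r$, the case $r=0$ being trivial.

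Let $x\in f\Lambda_{2j}f$. If $\ell$ is large, Lemma \ref{ring} shows that $x,\dots,x^4$ have integral traces. So the characteristic polynomial of $x$ on the image of $f$ lies in $R[t]$. Suppose that for some $x$ it has two distinct roots modulo $p$. Hensel's lemma then gives $f=f'+f''$, with idempotents of smaller rank that are $R$-linear combinations of $f,x,x^2,x^3$. They have complexity $O_{c,j}(1)$ and lie in $\Lambda^\sharp_{\ell-O_{c,j}(1)}$. The induction hypothesis settles this case.

Otherwise $r\tr(x^2)\equiv(\tr x)^2\pmod p$ for all such $x$. By polarization,
\[
r\tr(xy)\equiv\tr x\,\tr y\pmod p\qquad(x,y\in f\Lambda_{2j}f).
\]
Let $m$ be the rank of our form. Choose $Y_i,Z_i\in\Lambda_j$ for $1\le i\le m$ with $\tr(Y_ifZ_k)\equiv\delta_{ik}$, and put $u_{ik}=Y_ifZ_k$. Then
\[
\tr(u_{ik}u_{i'k'})=\tr\big(fZ_kY_{i'}f\cdot fZ_{k'}Y_if\big)\equiv r^{-1}\delta_{i'k}\delta_{ik'}\pmod p.
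\]
So the $u_{ik}$ are linearly independent. Moreover, if $X=\sum c_{ik}u_{ik}$ is an integral matrix, then pairing it with the $u_{i'k'}$ shows that $|c_{ik}|\le p^c$.

Replace $f$ in this expression for $X$ by an approximation modulo $p^{c+1}$ from the linear span of $\Lambda_{c(c+1)}$. This does not change $X$ modulo $p$. By (A), the reduction of $X$ therefore lies in $\overline\Lambda_{\ell_1}$, where $\ell_1=2j+c(c+1)$. The reductions of all such $X$ form a space $U\subseteq\overline\Lambda_{\ell_1}$ of dimension $m^2$. We may assume $\ell\ge2(\ell_1+C)$. Then (C$_\ell$) gives $m\le\sqrt3\,n\le2(n-C)$, which suffices if $r\ge2$.

Finally let $r=1$, and suppose that $m>n-C$. Write $f=a\otimes b$, so that $u_{ik}=Y_ia\otimes Z_k^*b$. Then $U=V\otimes W$ for subspaces $V,W\subseteq\Fb^N$ of dimension $m>2n/3$. For $\ell_1\le i\le\ell_1+C$ put
\[
V_i=\{v\in\Fb^N:v\otimes W\subseteq\overline\Lambda_i\}.
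\]
These spaces contain $V$, increase with $i$, and satisfy $\overline\Lambda_1V_i\subseteq V_{i+1}$. Suppose that $\langle v,v'\rangle\ne0$ for some $v,v'\in V_i$. Then \eqref{tensor} gives
\[
W\otimes W=(v\otimes W)^*(v'\otimes W)\subseteq\overline\Lambda_{2i},
\]
contrary to (C$_\ell$). So each $V_i$ is isotropic, and $n-C<\dim V_i\le n$. Two consecutive spaces must therefore coincide. This gives an invariant isotropic subspace of dimension greater than $n-C$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{propnoinv}}
The sum $\sum_{k=1}^4a_k(\gamma,\omega^i)$ is non-decreasing in $i$ and lies between $0$ and $16$. So every $\gamma\in S_\nu(\Lambda)$ is stable for one of the modules $\Lambda_{\omega^i}$ with $0\le i\le16$. We take $\ell_0=\omega^{16}\ell$, with $\ell$ to be chosen below. Each of these modules then satisfies (A), (B), (C$_\ell$) and the hypothesis on invariant subspaces. Replacing $\Lambda$ by one of them, we need only cover the stable elements of $S_\nu(\Lambda)$. For each stable $\gamma$ we fix the data of Lemma \ref{polar}. We sort the matrices in three steps.

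\emph{Step 1: reference idempotents.} For $1\le r\le4$, let $\mc E_r$ be the set of all idempotents of rank $r$ that occur as some $e_s$. For $e,f\in\mc E_r$ put
\[
(e,f)=\tr\big(\textstyle\bigwedge^re\cdot\bigwedge^rf\big).
\]
This is the determinant of $efe$ on the image of $e$. The characteristic polynomial of $efe$ on that space is integral, since $efe\in\B_\omega$. Also $(e,e)=1$.

If the distinct members of a subset of $\mc E_r$ pair into $p\Z_p$, then their $r$-th exterior powers are linearly independent. So such a subset has at most $N^8$ elements. Choose a maximal one. For every $e\in\mc E_r$ it contains an $f$ such that $(e,f)$ is a unit. By the Cayley--Hamilton theorem we then have $e\in ef\B_\omega$.

In this way we attach an idempotent $f_s$ to each $e_s$, with $f_s=0$ if $e_s=0$. We sort the matrices $\gamma$ according to $(f_1,\dots,f_4)$. This gives $O_n(1)$ classes. Put
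\[
x_s(\gamma)=we_sf_s,\qquad y(\gamma)=\Big(1-\sum_se_s\Big)\gamma.
\]
Lemma \ref{polar} gives $p^sx_s(\gamma)\in\B_\omega$ and $\gamma^{-1}x_s(\gamma)\in\B_\omega$. It also gives $e_s\gamma\in we_s\B_\omega\subseteq x_s(\gamma)\B_\omega$. Hence
\begin{equation}\label{dec}
\gamma\in y(\gamma)+\sum_sx_s(\gamma)\B_\omega,\qquad\text{where }y(\gamma),\ \gamma^{-1}y(\gamma),\ \gamma^{-1}x_s(\gamma)\in\B_\omega.
\end{equation}

\emph{Step 2: polar parts.} Fix a class and an index $s$, and let $f=f_s$ have rank $r$. Consider any set of matrices $b\in\B_j$ with $b=bf$. By Lemma \ref{ring}, for each $b$ there is $b_1\in\Lambda_{O(1)}\subseteq\Lambda_j$ such that
\[
\tr(bZ)\equiv\tr(b_1fZ)\pmod p\qquad(Z\in\Lambda_{j-O(1)}).
\]
By Lemma \ref{rank}, at most $p^{(n-C)r}$ linear forms in $Z$ occur on the right. So the set splits into at most $p^{(n-C)r}$ parts, within each of which $p^{-1}(b-b')\in\B_j$.

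We apply this to the matrices $b=p^sx_s(\gamma)$. In each part we fix $b'$ and apply it again to the matrices $p^{-1}(b-b')$, and so on, $s$ times in all. We do this for every $s$. Since $\sum s\rk f_s\le|\nu|$, each class splits into at most $p^{(n-C)|\nu|}$ classes, within each of which
\[
x_s(\gamma)-x_s(\gamma')\in\B_j\qquad(1\le s\le4).
\]
Insert this into \eqref{dec} and take adjoints. As $\gamma^*=\gamma^{-1}$, we obtain
\begin{equation}\label{dual}
\gamma^{-1}\in\B_j+\sum_t\B_j\,x_t(\gamma')^*
\end{equation}
for any $\gamma,\gamma'$ in the same class.

\emph{Step 3: a bounded refinement.} In each class from Step 2 fix an element $\gamma_0$. The matrix $x_t(\gamma_0)^*x_s(\gamma)$ has norm at most $p^{O(1)}$. It lies in the space $f_t^*\Mat_N(\Q_p)f_s$, whose dimension is at most $16$. We sort the matrices $\gamma$ according to these sixteen matrices modulo $\Mat_N(\Z_p)$. Each class splits into at most $p^{C_0}$ classes, where $C_0$ is an absolute positive integer independent of $j$, $\omega$ and $C$.

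We claim that the final classes are coherent. Let $\gamma,\gamma'$ lie in one of them, and put $z_s=x_s(\gamma')-x_s(\gamma)$. Then $z_s\in\B_j$ by Step 2, and $x_t(\gamma_0)^*z_s\in\B_j$ by Step 3. Applying \eqref{dual} to the pair $\gamma,\gamma_0$ gives $\gamma^{-1}z_s\in\B_j$. By \eqref{dec} it follows that
\[
\gamma^{-1}x_s(\gamma')\in\B_j.
\]
Next, $\gamma'$ is symplectic, so
\[
x_t(\gamma')^*y(\gamma')=\big(\gamma'^{-1}x_t(\gamma')\big)^*\big(\gamma'^{-1}y(\gamma')\big)\in\B_j.
\]
Applying \eqref{dual} to the pair $\gamma,\gamma'$ gives $\gamma^{-1}y(\gamma')\in\B_j$. Now \eqref{dec} for $\gamma'$ shows that $\gamma^{-1}\gamma'\in\B_j$. In particular its trace is integral, which proves the claim.

It remains to fix the constants. Put $C=C_0+7$. Take $j$ larger than all the $O(1)$ terms above; they do not depend on $j$, $\omega$ or $C$. The idempotents $f_s$ have complexity at most $c$ and lie in $\Lambda^\sharp_{\omega-c}$, for an absolute $c$. Take $\ell=\ell(c,j,C)$ from Lemma \ref{rank}, and then $\omega=j+\ell+c$, so that the lemma applies to each $f_s$. The number of classes is
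\[
\ll_np^{(n-C)|\nu|+C_0}\le p^{n|\nu|-7}\le p^{\varrho(\nu)-1},
\]
because $1\le|\nu|\le4$ and $\varrho(\nu)\ge n|\nu|-6$. \qed

\end{document}
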